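# Unconditional convergence of the vectorial Allen–Cahn equation and of multiphase thresholding to mean curvature flow with junctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that well-prepared solutions of the vectorial Allen–Cahn equation converge to multiphase mean curvature flow for as long as that flow is smooth. The potential is any nonnegative $C^1$ function with finitely many zeros whose surface tensions satisfy a no-wetting condition. For three wells, the strict triangle inequality suffices. We prove the same for the multiphase thresholding scheme. Neither theorem assumes convergence of the energies at positive times, and both hold in every dimension.

## 1. Introduction

Multiphase mean curvature flow has two standard approximations. The first is the system
$$\partial_t u_\varepsilon=\Delta u_\varepsilon-\varepsilon^{-2}\nabla W(u_\varepsilon)\tag{AC}$$
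with a multi-well potential $W$. Bronsard and Reitich [BR] predicted in 1993, by formal asymptotics, that its interfaces move by mean curvature and meet at Herring's angles. The second is the thresholding scheme of Merriman, Bence and Osher [MBO], extended to unequal surface tensions by Esedoḡlu and Otto [EO].

In the scalar two-phase case, convergence is classical [Il, Ev, BG]. With junctions there is no comparison principle, and energy may be lost in the limit.

**Best previous results.**

* Laux and Simon [LS], and Steinke [St], prove convergence of (AC) for general potentials. They *assume* that the time-integrated energies converge to the energy of the limit.
* Fischer and Marveggio [FM] prove unconditional convergence, with rate $\varepsilon^{1/2}$, to smooth planar networks and double bubbles. They need equal surface tensions, unique geodesics between the wells, and a structural hypothesis on $W$. As they note, it excludes $C^2$ potentials with quadratic growth at the wells.
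* Laux and Takasao [LT] prove global convergence to a Brakke flow for a specially designed, $\varepsilon$-dependent, weakly coupled potential.
* Dai, Fu, Wang and Wang [DFWW], building on Bethuel [Be], derive a balance law for the limiting energy measure in the plane, for general nondegenerate potentials. It contains an undetermined tangential density, and they do not identify the motion of the phases.
* For thresholding, the multiphase theorems of Laux and Otto [LO1, LO2] and Laux and Lelmi [LL] assume energy convergence. We know of no unconditional result with junctions.

**What is new.** Theorems A and B prove convergence to the smooth flow without the energy assumption and without structural hypotheses on $W$. They cover, for example, $W(u)=|u^3-1|^2$ on $\mathbb C$ and the original scheme of [MBO]. They follow from unconditional, global-in-time convergence to a weak solution (Theorem C) and a weak–strong uniqueness principle (Theorem D). We obtain no rate, and we do not claim that the limit is a Brakke flow after singularities.

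**Method.** We follow the strategy that Hensel and Moser [HM] used for the scalar contact angle problem, which builds on [FHLS, FLS]. One constructs a gradient flow calibration adapted to the singular geometry, and then proves a Gronwall inequality for a relative energy. In [HM] the excess contact energy is not shown to vanish beforehand. It is put into the relative energy, which works because its first variation is bounded by its own size.

We apply this idea to *all* the energy lost in the limit. We show that the lost stress is bounded by the lost energy, and that the dissipation controls the true velocity of the phases with the sharp constant. Equipartition of energy, which can fail for systems [Be], is not needed.

## 2. Results

Let $d\ge2$. Let $\Omega$ be the flat torus $\mathbb T^d$, or a bounded smooth domain in $\mathbb R^d$ with unit normal $\nu$. Put $Q_t=\Omega\times(0,t)$ and $Q=Q_T$. Let $\mathcal B$ be the set of smooth fields $B:\overline Q\to\mathbb R^d$ tangent to $\partial\Omega$. We write $\nabla$ for the spatial gradient, with $(\nabla B)_{kl}=\partial_lB_k$, and $D=(\partial_t,\nabla)$. The index $0$ denotes time.

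Surface tensions $\sigma_{ij}$ form a metric on $\{1,\dots,N\}$. A partition $\chi=(\chi_1,\dots,\chi_N)$ of $\Omega$ into sets of finite perimeter has interfaces $I_{ij}=\Omega\cap\partial^*\{\chi_i=1\}\cap\partial^*\{\chi_j=1\}$ and energy
$$E[\chi]=\sum_{i<j}\sigma_{ij}\mathcal H^{d-1}(I_{ij}).$$

### 2.1 Regular flows

**Definition 1.** A *regular flow* is a cover of $\overline Q$ by closed sets $K_1,\dots,K_N$, with indicator functions $\bar\chi_i$, such that the following holds at each point of $\overline Q$. Let $S$ be the set of $i$ for which $K_i$ contains the point.

**(R1)** Near the point, $K_i=\{f_i=\max_{j\in S}f_j\}$ for $i\in S$, where the $f_i$ are smooth and the gradients $\nabla f_i$ are affinely independent.

The time slices of $\bar I_{ij}=K_i\cap K_j$ are then smooth hypersurfaces with corners. Their normal $\bar n_{ij}$ and normal velocity $\bar V_{ij}$ are given by $(-\bar V_{ij},\bar n_{ij})=D(f_j-f_i)/|\nabla(f_j-f_i)|$.

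**(R2)** We have $\bar V_{ij}=-\operatorname{div}_{\bar I_{ij}(t)}\bar n_{ij}$ on $\bar I_{ij}$, and $\bar n_{ij}\cdot\nu=0$ where $\bar I_{ij}$ meets $\partial\Omega$. On $K_i\cap K_j\cap K_l$, Herring's condition holds:
$$\sigma_{ij}\bar n_{ij}+\sigma_{jl}\bar n_{jl}+\sigma_{li}\bar n_{li}=0.$$

**(R3)** (No wetting.) There are $z_1,\dots,z_N\in\mathbb R^d$ with $z_i-z_j=\sigma_{ij}\bar n_{ij}$ at the point for distinct $i,j\in S$, and $|z_i-z_j|<\sigma_{ij}$ for all other pairs $i\ne j$.

For triple junctions, (R1) is the usual notion of a smoothly evolving network or cluster. Indeed, let $g_{12},g_{23},g_{31}$ be defining functions of the three interfaces, with $\nabla g_{ij}$ pointing along $\bar n_{ij}$. Hadamard's lemma and Herring's condition give $g_{31}=-ag_{12}-bg_{23}$ with smooth $a,b>0$. Take $(f_1,f_2,f_3)=(0,ag_{12},-g_{31})$.

For short-time existence see [BR, MNPS, DGK]. Smoothness at $t=0$ requires the usual compatibility conditions. Higher junctions, such as quadruple points, are allowed, but smoothness there is a hypothesis which we do not claim to be typical.

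Condition (R3) is a strict form of the paired calibration condition of Lawlor and Morgan [LM]. It is **automatic** if $\sigma_{ij}=|p_i-p_j|$ for affinely independent points $p_i$, which is the assumption of [FHLS]. This includes equal tensions for any $N$, and all tensions with strict triangle inequalities for $N=3$. To see it, note that Herring's condition provides $z_i$ for $i\in S$. The map $p_i\mapsto z_i$ extends to an isometry on the affine hull of $\{p_i:i\in S\}$. Compose it with the orthogonal projection onto that hull. By affine independence, the projection strictly shortens every other edge.

### 2.2 Convergence to regular flows

Let $W\in C^1(\mathbb R^M;[0,\infty))$ have zero set $\{q_1,\dots,q_N\}$. Put
$$d_W(u,u')=\inf_{\gamma:\,u\to u'}\int\sqrt{2W(\gamma)}\,|\gamma'|,\qquad E_\varepsilon(u)=\int_\Omega\frac\varepsilon2|\nabla u|^2+\frac1\varepsilon W(u).$$
By *solutions of* (AC) we mean solutions $u_\varepsilon\in H^1(0,T;L^2)\cap L^2(0,T;H^2)$ with $\partial_\nu u_\varepsilon=0$ that are bounded in $L^\infty$ uniformly in $\varepsilon$.

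**Theorem A.** *Let $\bar\chi$ be a regular flow for $\sigma_{ij}=d_W(q_i,q_j)$. Let $u_\varepsilon$ be solutions of* (AC) *with*
$$u_\varepsilon(0)\to\sum_iq_i\bar\chi_i(0)\ \text{ in }L^1,\qquad E_\varepsilon(u_\varepsilon(0))\to E[\bar\chi(0)].$$
*Then $u_\varepsilon\to\sum_iq_i\bar\chi_i$ in $C([0,T];L^1)$, and $E_\varepsilon(u_\varepsilon(t))\to E[\bar\chi(t)]$ for every $t<T$.*

If $W\in C^2$ and $u\cdot\nabla W(u)\ge0$ for large $|u|$, such initial data exist by Baldo's $\Gamma$-convergence theorem [Ba], and such solutions exist by the maximum principle.

For thresholding, let $\Omega=\mathbb T^d$ and $P_h=e^{h\Delta}$. Assume that $\sigma_{ij}=|q_i-q_j|^2$ for some $q_i\in\mathbb R^M$. Equivalently, $\sigma$ is conditionally negative semidefinite, which is the stability condition of [EO]. Given $\chi^{k-1}$, the partition $\chi^k$ assigns $x$ to a phase $i$ that minimises $\sum_j\sigma_{ij}P_h\chi_j^{k-1}(x)$. Ties are broken in any measurable way. The associated energy $E_h$ of [EO] is recalled in Section 5.

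**Theorem B.** *Let $\bar\chi$ be a regular flow and $\chi^0=\bar\chi(0)$. Then, as $h\to0$,*
$$\sup_{t\le T}\|\chi^{\lfloor t/h\rfloor}-\bar\chi(t)\|_{L^1}\to0,$$
*and the energies at time $t$ converge to $E[\bar\chi(t)]$ for every $t<T$.*

### 2.3 Dissipative solutions

Let $\chi\in BV(Q)$ be a partition of space-time. For $i<j$, let $\Sigma_{ij}$ be the common reduced boundary of phases $i$ and $j$, with unit normal $\mathbf N=(\mathbf N_t,\mathbf N_x)$ pointing into phase $j$. Let $\Sigma$ be the union of these disjoint sets. By [AFP, Theorem 4.17], for bounded Borel fields $Z_i$,
$$\sum_i\int Z_i\cdot dD\chi_i=-\sum_{i<j}\int_{\Sigma_{ij}}(Z_i-Z_j)\cdot\mathbf N\,d\mathcal H^d.\tag{2.1}$$
Put $\sigma=\sigma_{ij}$ on $\Sigma_{ij}$, and
$$m=|\mathbf N_x|\,\mathcal H^d\llcorner\Sigma,\qquad\mu_\chi=\sigma m,\qquad(-V,n)=\mathbf N/|\mathbf N_x|\quad m\text{-a.e.}$$
By slicing [AFP, §3.11], $m\llcorner\Sigma_{ij}=\mathcal H^{d-1}\llcorner I_{ij}(t)\,dt$, and $n$ is the normal of $I_{ij}(t)$. We say that $\chi$ *has a velocity* if $\mathbf N_x\neq0$ holds $\mathcal H^d$-a.e. on $\Sigma$.

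**Definition 2.** A *dissipative solution* is a pair $(\chi,\mathsf E)$ with the following properties. The partition $\chi\in BV(Q)\cap C([0,T];L^1)$ has a velocity. The function $\mathsf E:[0,T]\to[0,\infty)$ is nonincreasing, and $\lambda(t):=\mathsf E(t)-E[\chi(t)]\ge0$ for a.e. $t$. Finally, there is a constant $\Lambda$ such that, for all $t\in[0,T]$ and $B\in\mathcal B$,
$$\begin{aligned}\mathsf E(t)+\frac12\int_{Q_t}V^2d\mu_\chi\le{}&\mathsf E(0)+\int_{Q_t}\Big[(I-n\otimes n):\nabla B+\frac12(B\cdot n)^2\Big]d\mu_\chi\\&+\Lambda\big(\|\nabla B\|_\infty+\|B\|_\infty^2\big)\int_0^t\lambda.\end{aligned}\tag{2.2}$$

For $\lambda=0$ this is a dual form of De Giorgi's inequality [HL2, LL, St]. Paying for errors with the energy defect is in the spirit of energy-variational solutions [EL].

**Theorem C.** *Let $T>0$ be arbitrary. Consider solutions of* (AC) *with bounded initial energies, or the thresholding scheme started from any partition of finite energy. Every sequence $\varepsilon\to0$, respectively $h\to0$, has a subsequence along which $u_\varepsilon\to\sum_iq_i\chi_i$, respectively $\chi^{\lfloor t/h\rfloor}\to\chi(t)$, in $L^1$ uniformly in $t$, and the energies converge to $\mathsf E(t)$ for every $t$. The pair $(\chi,\mathsf E)$ is a dissipative solution.*

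**Theorem D.** *Let $\bar\chi$ be a regular flow. Let $(\chi,\mathsf E)$ be a dissipative solution with $\chi(0)=\bar\chi(0)$ and $\mathsf E(0)\le E[\bar\chi(0)]$. Then $\chi=\bar\chi$, and $\mathsf E(t)=E[\bar\chi(t)]$ for all $t<T$.*

*Proof of Theorems A and B.* Every subsequential limit given by Theorem C satisfies the hypotheses of Theorem D. For thresholding, the bound on $\mathsf E(0)$ is (5.4) below. The limit is therefore unique, so the whole family converges. ∎

## 3. A criterion for dissipative solutions

Constants $C$ may depend on test functions, but not on $\varepsilon$, $h$ or the time step. The *density* of a measure with respect to another is that of its absolutely continuous part.

The first lemma is the standard compactness argument (compare [Ba, LS]).

**Lemma 3.** *Let $W\ge0$ be continuous with zero set $\{q_1,\dots,q_N\}$. Let $u_\varepsilon\in H^1(Q)$ be uniformly bounded, with*
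$$\sup_tE_\varepsilon(u_\varepsilon(t))+\int_Q\varepsilon|\partial_tu_\varepsilon|^2\le C.$$
*Along a subsequence, $u_\varepsilon\to\sum_iq_i\chi_i$ in $C([0,T];L^1)$ for a partition $\chi\in BV(Q)$, and*
$$G^\varepsilon_{\alpha\beta}:=\varepsilon\,\partial_\alpha u_\varepsilon\cdot\partial_\beta u_\varepsilon\rightharpoonup G_{\alpha\beta}\quad(0\le\alpha,\beta\le d),\qquad\tfrac2\varepsilon W(u_\varepsilon)\rightharpoonup\Pi$$
*as measures on $\overline Q$. The matrix $G$ is positive semidefinite. With $\psi_i=\sum_jd_W(q_i,q_j)\chi_j$,*
$$2\zeta\cdot D\psi_i\le\zeta\cdot G\zeta+\Pi\quad\text{on }Q,\text{ for all }\zeta\in\mathbb R^{1+d}.\tag{3.1}$$
*Moreover, $\mathcal H^d\llcorner\Sigma\ll\Pi$.*

*Proof.* Let $\psi_i^\varepsilon=d_W(q_i,u_\varepsilon)$. Restricting to lines gives $|\zeta\cdot D\psi^\varepsilon_i|\le\sqrt{2W(u_\varepsilon)}\,|(\zeta\cdot D)u_\varepsilon|$. Hence $\psi_i^\varepsilon$ is bounded in $BV(Q)$, in $L^\infty(0,T;BV(\Omega))$ and in $C^{1/2}([0,T];L^1)$. By Arzelà–Ascoli, a subsequence converges in $C([0,T];L^1)$.

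Since $\int_\Omega W(u_\varepsilon)\le C\varepsilon$, the distance from $u_\varepsilon$ to the wells tends to zero in $C([0,T];L^1)$. The functions $d_W(q_i,\cdot)$ separate the wells, so $u_\varepsilon$ converges as claimed. Each $\chi_i$ is a Lipschitz function of $\psi_i$, so it lies in $BV(Q)$. Young's inequality gives (3.1).

If $\Pi(Z)=0$, letting $\zeta\to0$ in (3.1) shows that $D\psi_i$ vanishes on every Borel subset of $Z$. On $\Sigma_{ij}$ we have $D\psi_i=d_W(q_i,q_j)\mathbf N\,\mathcal H^d$. Hence $\mathcal H^d(Z\cap\Sigma)=0$. ∎

**Lemma 4.** *Let $F$ be an $\mathbb R^{1+d}$-valued Radon measure on $Q$ whose space-time divergence is a Radon measure. Its density $f$ with respect to $\mathcal H^d\llcorner\Sigma$ satisfies $f\cdot\mathbf N=0$ a.e.*

*Proof.* Up to a null set, $\Sigma$ is covered by countably many $C^1$ hypersurfaces $\Gamma=\{\phi=0\}\cap O$, with $O$ open, $D\phi\ne0$, and $\mathbf N\parallel D\phi$ a.e. on $\Sigma\cap\Gamma$. Take $\varphi\in C_c^1(O)$, and $\eta\in C_c^1(\mathbb R)$ with $\eta'(0)=1$. Testing the divergence of $F$ with $r\varphi\,\eta(\phi/r)$ gives
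$$\int\varphi\,\eta'(\phi/r)\,D\phi\cdot dF=O(r).$$
As $r\to0$, dominated convergence gives $\int_\Gamma\varphi\,D\phi\cdot dF=0$. Since $\varphi$ is arbitrary, the claim follows. ∎

**Proposition 5.** *Let $\chi$ and $G$ be as in Lemma 3, and let $A=(G_{kl})_{k,l\ge1}$. Let $\mu\ge0$ be a measure on $\overline Q$ with time marginal $\mathsf E(t)\,dt$, where $\mathsf E:[0,T]\to[0,\infty)$ is nonincreasing. Assume:*

**(a)** $\mathcal H^d\llcorner\Sigma\ll\mu$.

**(b)** $\partial_t\mu-\sum_{k\ge1}\partial_kG_{0k}\le0$ *in distributions on $Q$.*

**(c)** *For all $t$ and $B\in\mathcal B$,*
$$\mathsf E(t)+\tfrac12G_{00}(Q_t)\le\mathsf E(0)+\int_{\overline{Q_t}}\nabla B:d(\mu I-A)+\tfrac12\int_{\overline{Q_t}}B\otimes B:dA.$$

*Then $\chi$ has a velocity, and the densities $\theta,g,a$ of $\mu,G,A$ with respect to $m$ satisfy*
$$an=\theta n,\qquad g_{00}\ge\theta V^2.\tag{3.2}$$
*Assume in addition:*

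**(d)** $\mu\ge\mu_\chi$ *and* $|A-n\otimes n\,\mu_\chi|\le C(\mu-\mu_\chi)$.

*Then $(\chi,\mathsf E)$ is a dissipative solution.*

*Proof.* Apply (c) to $\pm B$ with $\|B\|_\infty\le1$. This shows that $\partial_\alpha\mu-\sum_{k\ge1}\partial_kG_{\alpha k}$ is a Radon measure for $\alpha\ge1$. For $\alpha=0$ the same follows from (b), since a distribution with a sign is a measure.

Let $\tilde\theta,\tilde g$ be the densities of $\mu,G$ with respect to $\mathcal H^d\llcorner\Sigma$. Lemma 4 gives
$$\tilde\theta\,\mathbf N_\alpha=\sum_{k\ge1}\tilde g_{\alpha k}\mathbf N_k\qquad(0\le\alpha\le d).$$
By (a), $\tilde\theta>0$ a.e. Thus $\mathbf N_x=0$ would force $\mathbf N=0$, so $\chi$ has a velocity.

Dividing by $|\mathbf N_x|^2$ gives $an=\theta n$ and $\sum_kg_{0k}n_k=-\theta V$. Since $g\ge0$, Cauchy–Schwarz gives $\theta^2V^2\le g_{00}\,(n\cdot an)=g_{00}\theta$. This proves (3.2).

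Under (d) we have $\theta\ge\sigma$, so $G_{00}\ge V^2\mu_\chi$. In (c), replace $\mu$ by $\mu_\chi$ and $A$ by $n\otimes n\,\mu_\chi$. Since $(\mu-\mu_\chi)(\overline{Q_t})=\int_0^t\lambda$, the error is bounded by the last term of (2.2). ∎

For planar (AC), the relation $an=\theta n$ is due to Bethuel [Be] in the elliptic case and to [DFWW] in the parabolic case. The latter also uses the positivity of $G$. Identifying velocities through tangency in space-time follows an idea of [MR, ST].

## 4. Proof of Theorem C for the Allen–Cahn equation

Let $e_\varepsilon$ be the energy density. Multiplying (AC) by $\varepsilon\,\partial_\alpha u_\varepsilon$ gives, in distributions,
$$\partial_\alpha e_\varepsilon-\sum_{k\ge1}\partial_kG^\varepsilon_{\alpha k}=-G^\varepsilon_{0\alpha}\qquad(0\le\alpha\le d).\tag{4.1}$$
We also have the energy identity $E_\varepsilon(u_\varepsilon(t))+\int_{Q_t}G_{00}^\varepsilon=E_\varepsilon(u_\varepsilon(0))$. Lemma 3 therefore applies. By Helly's theorem we may assume that $E_\varepsilon(u_\varepsilon(t))\to\mathsf E(t)$ for all $t$. Then
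$$e_\varepsilon\rightharpoonup\mu=\tfrac12(\operatorname{tr}A+\Pi).$$

Condition (a) follows from $\Pi\le2\mu$. Condition (b) is the limit of (4.1) with $\alpha=0$.

For (c), multiply the spatial identities in (4.1) by $B$ and integrate. The boundary terms vanish because $B\cdot\nu=0$ and $\partial_\nu u_\varepsilon=0$. With $A^\varepsilon$ the spatial block of $G^\varepsilon$, we get
$$\int_{Q_t}(e_\varepsilon I-A^\varepsilon):\nabla B=\int_{Q_t}\varepsilon\,\partial_tu_\varepsilon\cdot(B\cdot\nabla)u_\varepsilon\ge-\frac12\int_{Q_t}\big(G_{00}^\varepsilon+B\cdot A^\varepsilon B\big).$$
Combine this with the energy identity and let $\varepsilon\to0$. The $G_{00}$ term is lower semicontinuous. The other terms converge because $\int_\Omega(e_\varepsilon+|A^\varepsilon|)$ is bounded uniformly in time. This proves (c).

For (d), let $p$ be the density of $\Pi$ with respect to $m$. By (3.2), $a=\theta\,n\otimes n+a'$ with $a'\ge0$. Put $\tau=\operatorname{tr}a'$. Then $p=2\theta-\operatorname{tr}a=\theta-\tau$.

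Take densities in (3.1), first for rational $\zeta$ and then, by continuity, for all $\zeta$. The choice $\zeta=(0,sn)$ gives $2s\sigma\le s^2\theta+p$ for all $s$. Therefore
$$\sigma\le\sqrt{\theta(\theta-\tau)}\le\theta-\tau/2.$$
Thus $\theta\ge\sigma$, and the matrix $a-\sigma\,n\otimes n=(\theta-\sigma)n\otimes n+a'$ is nonnegative with trace at most $3(\theta-\sigma)$.

The parts of $A$ and $\mu$ that are singular with respect to $m$, including those on $\partial Q$, satisfy $A^s\ge0$ and $\operatorname{tr}A^s\le2\mu^s$. This proves (d), and Proposition 5 applies. ∎

## 5. Proof of Theorem C for thresholding

Put $U^k=\sum_iq_i\chi_i^k$. Expanding $\sigma_{ij}=|q_i-q_j|^2$ shows that
$$U^k(x)\ \text{ minimises }\ |q|^2-2q\cdot P_hU^{k-1}(x)\ \text{ over }q\in\{q_1,\dots,q_N\}.\tag{5.1}$$
For $t\in[(k-1)h,kh)$ we abbreviate
$$U=U^{k-1},\quad U^+=U^k,\quad\delta=U^+-U,\quad v=P_hU,\quad w=P_h|U|^2.$$
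We write $f_*=P_{h/2}f$, and $\|\cdot\|$ for the norm of $L^2(\mathbb T^d)$. Sums over time steps run over $1\le k\le T/h+1$.

Let $\varepsilon=2\sqrt{\pi h}$ and $\ell=\sqrt{2h}$. Let $\langle\cdot\rangle$ denote the average over a standard Gaussian $y\in\mathbb R^d$, so that $P_hf(x)=\langle f(x-\ell y)\rangle$. Define
$$\rho_h(x,t,y)=\frac\varepsilon{4h}|U(x-\ell y)-U(x)|^2,\qquad e_h=\langle\rho_h\rangle,\qquad A_h=\langle(y\otimes y-I)\rho_h\rangle.$$
Expanding the square and differentiating the heat kernel gives
$$\begin{aligned}\tfrac{4h}\varepsilon e_h&=w-2U\cdot v+|U|^2,\\-\tfrac{2\ell}\varepsilon\langle y\rho_h\rangle&=\nabla w-2U\cdot\nabla v,\\\tfrac2\varepsilon A_h&=\nabla^2w-2U\cdot\nabla^2v.\end{aligned}\tag{5.2}$$
Here products with $U$ are taken in $\mathbb R^M$. The energy is
$$E_h(U)=\int e_h\,dx=\frac\varepsilon{2h}\int U\cdot(U-P_hU).$$

### Step 1: Bounds, compactness and condition (a)

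Let $\mathcal L(Z)=\int|Z|^2-2Z\cdot v$. By (5.1), $U^+$ minimises $\mathcal L$ among maps with values in $\{q_i\}$. As in [EO], expanding the quadratic form gives
$$E_h(U^+)-E_h(U)+\frac\varepsilon{2h}\|\delta_*\|^2=\frac\varepsilon{2h}\big(\mathcal L(U^+)-\mathcal L(U)\big)\le0.\tag{5.3}$$

Slicing along lines and the triangle inequality for $\sigma$ give
$$\int|U^0(x-z)-U^0(x)|^2dx\le\sum_{i<j}\sigma_{ij}\int_{I_{ij}}|z\cdot n|\,d\mathcal H^{d-1}.$$
Since $\varepsilon\ell/(4h)=\sqrt{\pi/2}=1/\langle|y_1|\rangle$, it follows that
$$E_h(U^0)\le E[\chi^0].\tag{5.4}$$

From (5.3) and Cauchy–Schwarz we obtain the first two of the following bounds. The third follows from $se^{-s}\le1-e^{-s}$ in Fourier variables, which gives $\varepsilon\|\nabla U_*\|^2\le2E_h(U)$.
$$\sum\|\delta_*\|^2\le Ch^{1/2},\qquad\sum\|\delta_*\|\le Ch^{-1/4},\qquad\|\nabla U_*\|\le Ch^{-1/4}.\tag{5.5}$$

The function $y\mapsto\int\rho_h\,dx$ is subadditive, by the triangle inequality, and its Gaussian average is bounded. Writing $y=y'+(y-y')$ and averaging over $|y'|\le1$ bounds it on the unit ball. Hence
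$$\int\rho_h(x,t,y)\,dx\le C(1+|y|).\tag{5.6}$$

Let $u_h=U_*+(t/h-k+1)\delta_*$ be the piecewise linear interpolation of the $U^k_*$. Jensen's inequality and a comparison of heat kernels give $|U_*-U|^2\le C\varepsilon e_h$. With $W=\operatorname{dist}^2(\cdot,\{q_i\})$, we therefore have
$$W(u_h)\le|u_h-U|^2\le C\varepsilon e_h+2|\delta_*|^2.\tag{5.7}$$

By (5.5) and (5.7), Lemma 3 applies to $u_h$ and yields $\chi$, $G$ and $\Pi$. They also show that $U\to\sum_iq_i\chi_i$ in $L^1$, uniformly in time. Pass to a further subsequence along which $e_h\rightharpoonup\mu$ and the energies converge pointwise to $\mathsf E$. Since $\varepsilon^{-1}h\sum\|\delta_*\|^2\to0$, (5.7) gives $\Pi\le C\mu$. This proves (a).

### Step 2: $A_h$ converges to $A$

We have $\|\nabla\delta_*\|^2\le\|\delta_*\|\,\|\Delta P_{h/2}\delta\|\le Ch^{-1}\|\delta_*\|$. Thus $\varepsilon h\sum\|\nabla\delta_*\|^2\to0$, and we may replace $\nabla u_h$ by $\nabla U_*$ when computing $G$.

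For smooth $\varphi$, the commutator $\nabla P_{h/2}(\varphi U)-\varphi\nabla U_*$ is uniformly bounded. Indeed, the gradient of the heat kernel has first absolute moment independent of $h$. The last identity in (5.2) therefore gives
$$\int\varphi\,(A_h)_{jl}=\varepsilon\int\partial_jP_{h/2}(\varphi U)\cdot\partial_lU_*+O(\varepsilon)=\varepsilon\int\varphi\,\partial_jU_*\cdot\partial_lU_*+O(h^{1/4}).$$
By (5.6), $\int|A_h|\,dx\le C$. Hence $A_h\rightharpoonup A$.

### Step 3: Condition (b)

As in [LO2], we localise the minimality (5.1). We use the following expansion. For a trigonometric polynomial $\varphi$ and $h\le1$,
$$\int\varphi\,f\cdot P_hg=\int\varphi\,f_*\cdot g_*+\frac h2\int\nabla\varphi\cdot(g_*\cdot\nabla f_*-f_*\cdot\nabla g_*)+R,\tag{5.8}$$
where $|R|\le Ch\min\{\|f_*\|\|g\|,\|f\|\|g_*\|\}$.

To prove it, take $\varphi=e^{i\kappa\cdot x}$. Only frequencies $\eta$ of $f$ and $\eta'$ of $g$ with $\eta+\eta'+\kappa=0$ interact. For these,
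$$e^{-h|\eta'|^2}=e^{-h|\eta|^2/2}e^{-h|\eta'|^2/2}e^s,\qquad s=-\tfrac h2\kappa\cdot(\eta-\eta').$$
The terms $1+s$ of $e^s$ give the two integrals in (5.8). Since $|s|\le Ch(1+\min\{|\eta|,|\eta'|\})$, the product of $|e^s-1-s|\le s^2e^{|s|}$ with either Gaussian factor is at most $Ch$. Cauchy–Schwarz now bounds $R$.

Put $\tilde e(U)=\frac\varepsilon{2h}U\cdot(U-P_hU)$. By (5.2), $\int\varphi\,(\tilde e(U)-e_h)=O(\varepsilon)$. By (5.1), $|U^+|^2-|U|^2\le2\delta\cdot P_hU$ pointwise. Hence
$$\tilde e(U^+)-\tilde e(U)\le\frac\varepsilon{2h}\big(\delta\cdot P_hU-U\cdot P_h\delta-\delta\cdot P_h\delta\big).$$

Let $\varphi\ge0$. Formula (5.8) gives $\int\varphi\,\delta\cdot P_h\delta\ge-Ch\|\delta_*\|$. Together with an integration by parts, it also gives
$$\int\varphi\,(\delta\cdot P_hU-U\cdot P_h\delta)=-2h\int\delta_*\cdot(\nabla\varphi\cdot\nabla)U_*+O(h\|\delta_*\|).$$
Since $\delta_*=h\,\partial_tu_h$, we conclude that
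$$\int\varphi\,\big(\tilde e(U^+)-\tilde e(U)\big)\le-h\int\varepsilon\,\partial_tu_h\cdot(\nabla\varphi\cdot\nabla)U_*+C\varepsilon\|\delta_*\|.$$

Multiply by $\zeta(kh)$, where $0\le\zeta\in C_c^\infty(0,T)$, and sum by parts. By (5.5) the errors add up to $O(h^{1/4})$. In the limit,
$$-\int\zeta'\varphi\,d\mu+\sum_{l\ge1}\int\zeta\,\partial_l\varphi\,dG_{0l}\le0.$$
These test functions suffice, as one sees by convolving with a Fejér kernel in $x$ and a mollifier in $t$. This proves (b).

### Step 4: Condition (c)

We compare $U^+$ with the previous iterate transported by $B$, as is done in [DS] for a different scheme. Freeze $B$ at time $(k-1)h$. For small $h$, the map $\Phi=\mathrm{id}+hB$ is a diffeomorphism. Put $\tilde U=U\circ\Phi^{-1}$. Then
$$\mathcal L(U^+)\le\mathcal L(\tilde U)=\int\big(|U|^2-2U\cdot v\circ\Phi\big)\det\nabla\Phi.$$

By (5.5), $\|\nabla^jv\|\le Ch^{1/4-j/2}$ for $j=1,2,3$. Expand $v\circ\Phi$ to second order, and use $\det\nabla\Phi=1+h\operatorname{div}B+O(h^2)$. This gives
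$$\mathcal L(\tilde U)-\mathcal L(U)=h\int\Big[(|U|^2-2U\cdot v)\operatorname{div}B-2B\cdot(U\cdot\nabla v)-hB\otimes B:(U\cdot\nabla^2v)\Big]+O(h^{7/4}).$$

Insert (5.2). The terms $w\operatorname{div}B+B\cdot\nabla w$ integrate to zero, and $\int B\otimes B:\nabla^2w=O(1)$. Thus
$$\frac\varepsilon{2h}\big(\mathcal L(\tilde U)-\mathcal L(U)\big)=h\int\Big[2e_h\operatorname{div}B-\frac2\ell B\cdot\langle y\rho_h\rangle+\frac12B\cdot A_hB\Big]+O(h^{5/4}).$$

The function $\rho_h$ is invariant under $(x,y)\mapsto(x-\ell y,-y)$. Using this and (5.6),
$$\frac2\ell\int B\cdot\langle y\rho_h\rangle=\frac1\ell\int\big\langle y\cdot(B(x)-B(x-\ell y))\rho_h\big\rangle=\int(A_h+e_hI):\nabla B+O(\ell).$$
Therefore (5.3) yields
$$E_h(U^+)-E_h(U)+\frac h2\,\varepsilon\|\partial_tu_h\|^2\le h\int\Big[(e_hI-A_h):\nabla B+\frac12B\cdot A_hB\Big]+Ch^{5/4}.$$
Sum over $k\le t/h$ and pass to the limit as in Section 4, using Step 2. This proves (c).

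### Step 5: Condition (d)

Fix a smooth $\varphi\ge0$ on $\overline Q$, and set
$$r_h(y)=\int_Q\varphi\,\rho_h(\cdot,y)-\sqrt{\pi/2}\int\varphi\,|y\cdot n|\,d\mu_\chi.$$
By (5.6), $|r_h(y)|\le C(1+|y|)$. We have $\sqrt{\pi/2}\,\langle|y\cdot n|\rangle=1$ and $\sqrt{\pi/2}\,\langle(y\otimes y-I)|y\cdot n|\rangle=n\otimes n$. Hence
$$\langle r_h\rangle\to\int\varphi\,d(\mu-\mu_\chi),\qquad\langle(y\otimes y-I)r_h\rangle\to\int\varphi\,d(A-n\otimes n\,\mu_\chi).\tag{5.9}$$

We use the triangle inequality twice. First, with $\phi_i=|U-q_i|^2$, it gives
$$\rho_h\ge\sqrt{\pi/2}\;|\phi_i(x-\ell y)-\phi_i(x)|/\ell.$$
So every weak limit of $\rho_h(\cdot,y)$ dominates $\sqrt{\pi/2}\,|y\cdot\nabla\sum_j\sigma_{ij}\chi_j|$, for each $i$. On $\Sigma_{ij}$ this measure equals $\sqrt{\pi/2}\,|y\cdot n|\mu_\chi$. Thus $\liminf r_h(y)\ge0$ for every $y$. By dominated convergence, the negative part satisfies $\langle(1+|y|^2)r_h^-\rangle\to0$. In particular, $\mu\ge\mu_\chi$.

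Second, it gives $\rho_h(x,t,2y)\le\rho_h(x,t,y)+\rho_h(x-\ell y,t,y)$. Hence
$$r_h(2y)\le2r_h(y)+C\ell(1+|y|)^2.$$
Since $(1+|y|^2)e^{-|y|^2/2}\le Ce^{-|y|^2/8}$, we obtain
$$\langle(1+|y|^2)|r_h|\rangle\le C\langle r_h^+(2y)\rangle+o(1)\le2C\langle r_h\rangle+o(1).$$
The constant in this last display depends only on $d$. Together with (5.9), this proves (d). Proposition 5 completes the proof of Theorem C. ∎

## 6. Every regular flow is calibrated

Calibrations with junctions were constructed for planar networks in [FHLS] and for double bubbles in [HL1]. Boundary contact in the planar two-phase case was treated in [HM]. The following construction covers all dimensions, junctions of any order, and contact with $\partial\Omega$.

**Proposition 6.** *For a regular flow there are $B\in\mathcal B$ and Lipschitz fields $\xi_1,\dots,\xi_N$ on $\overline Q$, tangent to $\partial\Omega$, with the following properties. The flow of $B$ carries $K_i(0)$ onto $K_i(t)$. For $i\ne j$, the field $\xi=\xi_{ij}:=(\xi_i-\xi_j)/\sigma_{ij}$ satisfies $|\xi|\le1$ and equals $\bar n_{ij}$ on $\bar I_{ij}$. With $D_t=\partial_t+B\cdot\nabla$ and $\omega=\sqrt{1-|\xi|^2}$, we have a.e. in $Q$*
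$$|\operatorname{div}\xi+B\cdot\xi|\le C\omega,\tag{6.1}$$
$$\big|(I-\xi\otimes\xi)\big(D_t\xi+(\nabla B)^T\xi\big)\big|\le C\omega,\tag{6.2}$$
$$|\xi\cdot D_t\xi|\le C\omega^2.\tag{6.3}$$

*Proof.* Let $d_{ij}(x,t)=\min\{1,\operatorname{dist}(x,\bar I_{ij}(t))\}$. We first construct $B\in\mathcal B$ and tangent Lipschitz fields $\xi_i$ such that:

1. on each $K_l$, the field $\xi_i$ is locally the restriction of a smooth field;
2. $\xi_{ij}=\bar n_{ij}$ and $B\cdot\bar n_{ij}=\bar V_{ij}$ on $\bar I_{ij}$;
3. $c\,d_{ij}^2\le1-|\xi_{ij}|^2\le C\,d_{ij}^2$ for some $c>0$.

We then show that the remaining assertions follow from these three properties.

**Step 1: Local coordinates.** Fix a base point in $\overline Q$, and relabel so that $S=\{1,\dots,k\}$. If $k=1$, take $\xi_i=0$ and $B=0$ nearby.

Otherwise, complete $f_2-f_1,\dots,f_k-f_1$ and $t$ to a chart by functions $s=(s_1,\dots,s_{d-k+1})$ of $x$. At a boundary point take $s_1=\operatorname{dist}(x,\partial\Omega)$, which is possible since $\bar n_{ij}\perp\nu$. Define $B$ locally by $D_t(f_j-f_1)=0$ and $D_ts=0$. This field is smooth and tangent to $\partial\Omega$, and $B\cdot\bar n_{ij}=\bar V_{ij}$.

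Put $y_i=\max_jf_j-f_i$ for $i\in S$. These functions are Lipschitz and smooth on each $K_l$, and $K_i=\{y_i=0\}$. Conversely, for any small $y\in[0,\infty)^k$, let $\Psi(y,s,t)$ be the point with coordinates $f_j-f_1=y_1-y_j$, $s$ and $t$. The map $\Psi$ is smooth and sends $\{y_i=0\}$ into $K_i$. Also $\Psi(y(x,t),s(x),t)=(x,t)$.

Let $i,j\in S$. Starting from $(x,t)$, replace $y_i$ and $y_j$ by zero and apply $\Psi$. This gives a point $(\bar x,t)\in\bar I_{ij}$ that *lies in every $K_l$ containing $(x,t)$*. Since $y_i$ and $y_j$ are Lipschitz and vanish on $\bar I_{ij}$,
$$d_{ij}\le|x-\bar x|\le C(y_i+y_j)\le C'd_{ij}.\tag{6.4}$$
For all other pairs, $d_{ij}$ is bounded below near the base point.

**Step 2: Local fields.** We construct the $\xi_i$ as smooth functions of independent variables $(y,s,t)$, and then substitute $y=y(x,t)$. This gives property 1. We write vectors in a smooth orthonormal frame. At a boundary point, its first vector is chosen to equal $\nu$ on $\partial\Omega$. Tangency then means that the first component vanishes for $s_1=0$.

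On the face $F_{ij}=\{y_i=y_j=0\}$ put $b_{ij}=\sigma_{ij}\bar n_{ij}\circ\Psi$. We claim that there are smooth tangent fields $\eta_i$, $i\in S$, with
$$\eta_i-\eta_j=b_{ij}\quad\text{on }F_{ij}.$$
Let $\eta_1=0$, and suppose $\eta_1,\dots,\eta_{j-1}$ have been constructed. Start with $\eta_j=0$. For $i=1,\dots,j-1$ in turn, add to $\eta_j$ the function $(\eta_i-b_{ij}-\eta_j)|_{y_i=y_j=0}$. This achieves the identity on $F_{ij}$. It preserves the identity on $F_{lj}$ for $l<i$. Indeed, there the added term is a value of $b_{il}+b_{lj}+b_{ji}$ on $F_{ij}\cap F_{lj}$, which is zero by Herring's condition. Tangency is preserved because $s$ is never changed. This proves the claim.

The function $|\eta_i-\eta_j|^2-\sigma_{ij}^2$ vanishes on $F_{ij}$. It therefore equals $c_{ij}y_i+c_{ji}y_j$ with smooth coefficients. For fixed $i$, the vectors $\eta_i-\eta_j$, $j\in S\setminus\{i\}$, are linearly independent near the base point, by (R1). For a constant $L$, let $w_i$ be the unique vector in their span with
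$$2(\eta_i-\eta_j)\cdot w_i=-c_{ij}-Ly_i\qquad(j\in S\setminus\{i\}).$$
Set $\xi_i=\eta_i+y_iw_i$. These fields are tangent, satisfy property 2, and obey
$$\sigma_{ij}^2-|\xi_i-\xi_j|^2=L(y_i^2+y_j^2)-|y_iw_i-y_jw_j|^2.$$
At the base point $y=0$, so the values of $w_i$ there do not depend on $L$. Choose $L>2\max_i|w_i|^2$ at that point, and shrink the neighbourhood. Then (6.4) gives property 3 for $i,j\in S$.

For the other phases use (R3), normalised by $z_1=0$. At a boundary point, first project all $z_i$ onto $\nu^\perp$, which preserves (R3). For $l\notin S$, let $\xi_l$ have constant components and equal $z_l$ at the base point. There $\xi_i=z_i$ for every $i$. The strict inequalities in (R3) persist nearby, which gives property 3 for the remaining pairs.

**Step 3: Gluing.** Combine finitely many local constructions with a smooth partition of unity: $\xi_i=\sum_\alpha\varphi_\alpha\xi_i^\alpha$ and $B=\sum_\alpha\varphi_\alpha B^\alpha$. Tangency and properties 1 and 2 are preserved. So is property 3, because
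$$1-|\xi_{ij}|^2=\sum_\alpha\varphi_\alpha\big(1-|\xi^\alpha_{ij}|^2\big)+\frac12\sum_{\alpha,\beta}\varphi_\alpha\varphi_\beta|\xi_{ij}^\alpha-\xi_{ij}^\beta|^2,$$
and $|\xi_{ij}^\alpha-\xi_{ij}^\beta|\le Cd_{ij}$ by property 2.

**Step 4: The differential conditions.** Work again near a base point. On $K_l$ we have $y_i=f_l-f_i$. The function $D_t(f_l-f_i)$ vanishes on $\bar I_{il}$, so it is $O(y_i)$ on $K_l$ by (6.4). Along trajectories of $B$ we thus have $|\frac d{dt}y_i|\le Cy_i$ for a.e. $t$. By Gronwall's inequality, the flow of $B$ preserves each $K_i$ in both time directions.

Fix $i,j,l\in S$ with $i\neq j$, and write $\xi=\xi_{ij}$. For other pairs $\omega$ is bounded below, so there is nothing to prove. Compute all derivatives from the smooth extensions of the fields on $K_l$. The set $\Gamma=K_l\cap\bar I_{ij}$ is invariant under the flow. By (6.4) and property 3, each point of $K_l$ lies within distance $C\omega$ of a point of $\Gamma$ at the same time. It therefore suffices to show that the expressions in (6.1) and (6.2) vanish on $\Gamma$, and that $D_t\omega^2$ vanishes on $\Gamma$ together with its spatial gradient.

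*Proof of (6.3).* The set $K_l(t)$ contains a small open cone with vertex at any of its points. Hence $0\le\omega^2\le Cd_{ij}^2$ implies that $\omega^2$ and $\nabla\omega^2$ vanish on $\Gamma$. By invariance, so do $D_t\omega^2$ and $D_t\nabla\omega^2$. Therefore $\nabla D_t\omega^2=D_t\nabla\omega^2+(\nabla B)^T\nabla\omega^2$ also vanishes on $\Gamma$.

*Proof of (6.2).* The flow $\Phi_t$ of $B$ transports $\bar I_{ij}$. Along a trajectory in $\Gamma$, the vector $\xi=\bar n_{ij}$ is therefore parallel to $(\nabla\Phi_t)^{-T}\bar n_{ij}(0)$. Differentiating shows that $D_t\xi+(\nabla B)^T\xi$ is parallel to the unit vector $\xi$ on $\Gamma$.

*Proof of (6.1).* Put $R_i=\operatorname{div}\xi_i+B\cdot\xi_i$. For $i\ne l$, we have just seen that $\nabla|\xi_{il}|^2=0$ on $\bar I_{il}$. So the normal part of the divergence of $\xi_{il}$ vanishes there, and (R2) gives
$$\operatorname{div}\xi_{il}=\operatorname{div}_{\bar I_{il}(t)}\bar n_{il}=-\bar V_{il}=-B\cdot\xi_{il}.$$
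Thus $R_i=R_l$ on $K_i\cap K_l$. Likewise $R_j=R_l$ on $K_j\cap K_l$. Hence $R_i=R_j$ on $\Gamma$. ∎

## 7. Proof of Theorem D

Take $(\xi_i,B)$ from Proposition 6. On $\Sigma_{ij}$ write
$$\xi=\xi_{ij},\qquad v=V-B\cdot n,\qquad w=n-\xi,\qquad\rho=1-\xi\cdot n.$$
Then
$$2\rho=|w|^2+\omega^2,\qquad|w\cdot\xi|=|\omega^2-\rho|\le\rho.\tag{7.1}$$
Taking $B=0$ in (2.2) shows that $V\in L^2(\mu_\chi)$.

Let $\mathcal C(t)=\sum_i\int_\Omega\chi_i\operatorname{div}\xi_i\,dx$. This function is continuous, because $\chi$ is continuous in $L^1$ and $\operatorname{div}\xi_i$ is weak-$*$ continuous in $L^\infty$. By the Gauss–Green theorem and tangency, for a.e. $t$,
$$\mathcal C(t)=\sum_{i<j}\sigma_{ij}\int_{I_{ij}(t)}\xi\cdot n\,d\mathcal H^{d-1}.$$
Hence the relative energy $\mathcal R=\mathsf E-\mathcal C$ satisfies, for a.e. $t$,
$$\mathcal R(t)=\lambda(t)+\sum_{i<j}\sigma_{ij}\int_{I_{ij}(t)}\rho\,d\mathcal H^{d-1}\ge0.\tag{7.2}$$
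Also $\mathcal R(0)=\mathsf E(0)-E[\bar\chi(0)]\le0$.

**Step 1: The evolution of $\mathcal C$.** The $\xi_i$ are only Lipschitz, so their derivatives need a meaning on $\Sigma$. Extend them to Lipschitz fields and mollify. Along a subsequence, the derivatives of the mollifications converge weak-$*$ in $L^\infty(m)$. On $\Sigma$, we let $D\xi_i$ denote these limits.

Each of (6.1)–(6.3) bounds an affine function of $D\xi$, with continuous coefficients, by a continuous function. These bounds hold for the mollifications up to errors that vanish locally uniformly. By convexity, they hold $m$-a.e. for the limits.

Let $X=(1,B)$, regard $\xi_i$ as a space-time vector with zero time component, and take $\eta\in C_c^\infty(Q)$. For smooth $\xi_i$, consider the row-wise divergence of the antisymmetric tensor $\eta(\xi_i\otimes X-X\otimes\xi_i)$:
$$Z_i=(D_t\eta)\xi_i-(\xi_i\cdot\nabla\eta)X+\eta\big[D_t\xi_i+(\operatorname{div}B)\xi_i-(\nabla B)\xi_i-(\operatorname{div}\xi_i)X\big].$$
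This field is divergence free and compactly supported, so $\int Z_i\cdot dD\chi_i=0$. Apply this to the mollified fields, use (2.1), and pass to the limit. Since $X\cdot(-V,n)=-v$, we obtain
$$\int\big[(D_t\eta)\,\xi\cdot n+v\,\xi\cdot\nabla\eta+\eta J\big]\,d\mu_\chi=0,$$
where
$$J=n\cdot D_t\xi+(\xi\cdot n)\operatorname{div}B-n\cdot(\nabla B)\xi+v\operatorname{div}\xi.$$

On the torus take $\eta=\zeta(t)$. On a domain take $\eta=\zeta(t)\,\vartheta(\operatorname{dist}(x,\partial\Omega)/r)$, where $\vartheta=0$ near $0$ and $\vartheta=1$ on $[1,\infty)$. The fields $B$ and $\xi$ are Lipschitz and tangent. Hence $B\cdot\nabla\eta$ and $\xi\cdot\nabla\eta$ are bounded uniformly in $r$, and they tend to zero pointwise in $Q$ as $r\to0$.

In both cases we get $\int\zeta'\mathcal C\,dt+\int\zeta J\,d\mu_\chi=0$. By continuity of $\mathcal C$,
$$\mathcal C(t)-\mathcal C(0)=\int_{Q_t}J\,d\mu_\chi\qquad\text{for all }t.\tag{7.3}$$

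**Step 2: The relative energy inequality.** Subtract (7.3) from (2.2). With $Y=D_t\xi+(\nabla B)^T\xi$, this gives
$$\mathcal R(t)-\mathcal R(0)\le\int_{Q_t}(J_1+J_2)\,d\mu_\chi+C\int_0^t\lambda,$$
where
$$J_1=-\tfrac12V^2+\tfrac12(B\cdot n)^2-v\operatorname{div}\xi=-\tfrac12v^2-v\,(\operatorname{div}\xi+B\cdot\xi+B\cdot w),$$
$$J_2=\rho\operatorname{div}B-w\cdot(\nabla B)w-w\cdot Y-\xi\cdot D_t\xi.$$

By (6.1), (7.1) and Young's inequality, $J_1\le-\frac14v^2+C\rho$. By (6.2) and (7.1),
$$|w\cdot Y|\le|w|\,|(I-\xi\otimes\xi)Y|+|w\cdot\xi|\,|\xi\cdot Y|\le C\rho.$$
Together with (6.3), this gives $|J_2|\le C\rho$. In view of (7.2), for every $t$,
$$\mathcal R(t)+\frac14\int_{Q_t}(V-B\cdot n)^2\,d\mu_\chi\le\mathcal R(0)+C\int_0^t\mathcal R.\tag{7.4}$$

**Step 3: Conclusion.** Since $\mathcal R(0)\le0$ and $\mathcal R\ge0$ a.e., Gronwall's inequality gives $\mathcal R=0$ a.e. Then (7.4) gives $V=B\cdot n$, that is, $\partial_t\chi_i+B\cdot\nabla\chi_i=0$ in $Q$.

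Let $\Phi_t$ be the flow of $B$, a smooth family of diffeomorphisms of $\overline\Omega$. The function $\chi_i(\Phi_t(x),t)$ has zero distributional time derivative and is continuous in $L^1$. It is therefore constant in time. The same flow transports $\bar\chi$, and $\chi(0)=\bar\chi(0)$. Hence $\chi=\bar\chi$.

Finally, $\lambda=0$ a.e., so the monotone function $\mathsf E$ agrees a.e. with the continuous function $E[\bar\chi(\cdot)]$. They therefore agree on $(0,T)$. They also agree at $0$, by monotonicity and the hypothesis on $\mathsf E(0)$. ∎
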